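\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bs}{\backslash}
\newcommand{\ev}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Twists of a single rank]{A converse theorem for $GL_n$ with twists of a single rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic representation of $GL_n(\BA)$ with automorphic central character is automorphic as soon as its twists by the cuspidal representations of one rank $m\geq[\frac n2]$ are nice. To obtain automorphy outside a finite set of finite places, one may prescribe the inertial classes of the twists at these places, and no local representation has to be given there.
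\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a global field, $\BA$ is its ring of adeles and $\psi$ is a non-trivial character of $F\bs\BA$. Fix $n\geq2$ and an irreducible generic representation $\pi$ of $GL_n(\BA)$ whose Satake parameters grow at most polynomially. For a cuspidal automorphic representation $\tau$ of $GL_m(\BA)$, the complete $L$-function $L(s,\pi\times\tau)$ is called \emph{nice} if it is entire, is bounded in vertical strips and satisfies
\[ L(s,\pi\times\tau)=\epsilon(s,\pi\times\tau,\psi)L(1-s,\widetilde\pi\times\widetilde\tau)\,.\]
As in \cite{JLi16}, we write $\CA(n,m)$ for the condition that this holds for every such $\tau$, and $\CA(n,0)$ for the condition that the central character of $\pi$ is automorphic.

Cogdell and Piatetski-Shapiro showed that $\pi$ is cuspidal automorphic if $\CA(n,m)$ holds for all $m\leq n-1$ (\cite{CPS94}) or, when $n\geq3$, for all $m\leq n-2$ (\cite{CPS99}). They attach to each vector $\xi$ two series of Whittaker functions, $U_\xi$ and $V_\xi$, and the problem is to prove that these are equal. Jacquet and Liu \cite[Theorem 2.4, Corollary 2.5]{JLi16} proved that the conditions with $m\leq n-3$ make the integral of $U_\xi-V_\xi$ over the center of the maximal unipotent subgroup vanish. This gave a second proof for the range $m\leq n-2$, which is the best range we know of in the literature. It is conjectured that the range $m\leq[\frac n2]$ is enough (\cite[Section 8, Conjecture 1]{CPS99}). The local analogue is a theorem of Chai \cite{Ch19} and of Jacquet and Liu \cite{JLi18}.

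Our purpose is to replace the range of ranks by a single rank. \emph{If $\CA(n,0)$ holds, and $\CA(n,m)$ holds for one integer $m\geq[\frac n2]$, then $\pi$ is automorphic.} The twists of lower rank serve only to decide whether $\pi$ is cuspidal. The conjecture for generic $\pi$ is a consequence. In particular, for $n\geq5$ the conditions with $m\leq n-3$ make the integrand of Jacquet and Liu vanish identically. The main result, Theorem \ref{Main}, goes further in four respects.

\begin{enumerate}
\item At a finite set $S$ of finite places, the inertial classes of the twists can be prescribed arbitrarily. For instance, $\tau_v$ may be required to be an unramified twist of one given supercuspidal representation. The conclusion then holds at every place outside $S$.
\item No representation is needed at the places of $S$. Their contribution to the functional equation may be any rational function on the chosen inertial class.
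\item Finitely many twists may be omitted. In particular they may have poles.
\item The condition on the central character is not needed, unless $n=2m+1$.
\end{enumerate}

By comparison, the form of the converse theorem used for functoriality (\cite[Sections 2 and 3]{CPS02}) requires all ranks up to $n-2$, with twists that are unramified at $S$ up to a fixed character. The missing local lifts at $S$ are handled there by the stability of $\gamma$-factors, which (2) makes unnecessary. Restrictions of a different kind, on the ramification at almost all places, are studied in \cite{CPS94}, \cite{BK16} and \cite{LZ26}. For $GL_2$, theorems with unspecified root numbers are proved in \cite{Bo19} and \cite{AK26}.

Over number fields the bound $[\frac n2]$ in our theorem cannot be lowered; see the end of Section 2. We do not decide whether a smaller rank, for instance $m=\frac n2-1$ for even $n$, still forces $\pi$ to agree with an automorphic representation at \emph{almost all} places.

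The proof uses the integrals of Cogdell and Piatetski-Shapiro and their idea of recovering an automorphic form from a congruence subgroup by weak approximation. A supercuspidal component removes the continuous spectrum, as in the simple trace formula. We also use the exchange of roots, which goes back to \cite{JPSS79} and is formalized in \cite[Section 7.1]{GRS11}. The new point is that one non-zero identity between Fourier coefficients of the two series is enough. The identity is needed for only one pair of vectors at $S$, and the two vectors may be different.

Section 2 recalls the facts we need and states the results. Section 3 contains three elementary lemmas on Fourier coefficients. The proofs of the results occupy Section 4.

\section{Preliminaries and the main result}

We put $G_n=GL_n$. We denote by $U_n$ its upper triangular unipotent subgroup and by $\omega_n$ the antidiagonal permutation matrix, and we set $\psi_{U_n}(u)=\psi(\sum u_{i,i+1})$. The standard basis of $F^n$ is $e_1,\dots,e_n$. Let $P_n$ be the stabilizer of the last coordinate form $e_n^*$, and $R_n$ the stabilizer of $e_1$. For an algebraic group $N$ we put $[N]=N(F)\bs N(\BA)$, with total measure $1$ if $N$ is unipotent. We abbreviate $\tau\otimes|\det|^s$ to $\tau[s]$.

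The letter $S$ always denotes a finite set of finite places, possibly empty, and we write $\BA=F_S\times\BA^S$. A \emph{generic representation} $\pi^S$ of $G_n(\BA^S)$ is a restricted tensor product of irreducible generic representations $\pi_v$, $v\notin S$, such that, for some constant $B$ and almost all $v$, the Satake parameters $\alpha$ of $\pi_v$ satisfy $q_v^{-B}\leq|\alpha|\leq q_v^B$. At infinity we use the Casselman--Wallach completion. We write $L^S$ and $\epsilon^S$ for the products of the local factors over all $v\notin S$, the infinite places included. We call $\pi^S$ \emph{automorphic} if there is an irreducible automorphic representation $\Pi$ of $G_n(\BA)$ with $\Pi_v\simeq\pi_v$ for every $v\notin S$.

Let $\Sigma$ be a finite multiset of cuspidal automorphic representations of total rank $n$, and let $I_v(\Sigma)$ be the representation parabolically induced from their components at $v$. We use the following two theorems.

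\begin{itemize}
\item[(L)] $\pi^S$ is automorphic if and only if there is a $\Sigma$ such that $\pi_v$ is a subquotient of $I_v(\Sigma)$ for every $v\notin S$ (\cite[Lemma 1, Proposition 2]{La79}).
\item[(JS)] $\Sigma$ is determined by the Satake parameters of $I_v(\Sigma)$ at almost all $v$ (\cite[Theorem 4.4]{JS81}).
\end{itemize}

\noindent We call $\Sigma$ the cuspidal support of $\pi^S$.

We next recall the integrals. Let $\pi$ be a generic representation of $G_n(\BA)$ and let $1\leq m<n$. For a vector $\eta$ of $\pi$, let $W_\eta$ be its Whittaker function and $\widetilde W_\eta(g)=W_\eta(\omega_n{}^tg^{-1})$. We embed $G_m$ in the upper left corner of $G_n$, put $l=n-m-1$, and set
\[ \alpha_m=\begin{pmatrix}0&1&0\\ I_m&0&0\\ 0&0&I_l\end{pmatrix},\quad
\overline u(x)=\begin{pmatrix}I_m&0&0\\ x&I_l&0\\ 0&0&1\end{pmatrix},\quad
w_{n,m}=\begin{pmatrix}I_m&0\\ 0&\omega_{n-m}\end{pmatrix}.\]
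The two series are
\[ U_\eta(g)=\sum_{\gamma\in U_n(F)\bs P_n(F)}W_\eta(\gamma g)\,,\qquad
V_\eta(g)=\sum_{\gamma\in U_n(F)\bs R_n(F)}W_\eta(\gamma g)\,.\]
They converge absolutely and locally uniformly, and the Whittaker coefficient of $U_\eta$ is $W_\eta$. We work with the linear forms
\[ \bU(\eta)=U_\eta(I_n)\,,\qquad \bV(\eta)=V_\eta(\alpha_m)\,.\]
By the Banach--Steinhaus theorem they are continuous in the archimedean component of $\eta$. The form $\bU$ is invariant under $P(F)$, where $P=P_n$. The form $\bV$ is invariant under $Q(F)$, where $Q$ is the stabilizer of $e_{m+1}$.

Let $Y$ be the unipotent radical of the standard parabolic subgroup of type $(m+1,1,\dots,1)$. Both $Y$ and $G_m$ lie in $P\cap Q$. For $h\in[G_m]$ put
\[ f_\eta(h)=\int_{[Y]}\bU(\pi(yh)\eta)\overline\psi_{U_n}(y)\,dy\,,\qquad
f'_\eta(h)=\int_{[Y]}\bV(\pi(yh)\eta)\overline\psi_{U_n}(y)\,dy\,.\]
If $\varphi$ is a smooth form in a unitary cuspidal representation $\tau$ of $G_m(\BA)$, put
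\[ I(s,\eta,\varphi)=\int_{[G_m]}f_\eta(h)\varphi(h)|\det h|^{s-\frac{n-m}2}\,dh\,,\]
and define $I'(s,\eta,\varphi)$ in the same way from $f'_\eta$. Suppose that $W_\eta=\prod W_v$ and that the $\overline\psi$-Whittaker function of $\varphi$ is $\prod W'_v$. The local integrals are
\begin{align*}
\Psi_v(s)&=\int W_v(h)W'_v(h)|\det h|^{s-\frac{n-m}2}\,dh\,,\\
\widetilde\Psi_v(s)&=\iint\widetilde W_v(h\,\overline u(x)\,w_{n,m})\widetilde W'_v(h)|\det h|^{s-\frac{n-m}2}\,dx\,dh\,,
\end{align*}
with $h\in U_m(F_v)\bs G_m(F_v)$ and $x\in M_{l\times m}(F_v)$.

\begin{proposition}[Cogdell, Piatetski-Shapiro, \cite{CPS94}, \cite{CPS99}, Section 5 of \cite{Cog02}]\label{Integrals}
For $\sigma$ large, the functions $f_\eta|\det|^\sigma$ and $f'_\eta|\det|^{-\sigma}$ are integrable on $[G_m]$. Moreover,
\begin{align*}
I(s,\eta,\varphi)&=\prod_v\Psi_v(s)&&(\mathrm{Re}\,s\gg0)\,,\\
I'(s,\eta,\varphi)&=\prod_v\widetilde\Psi_v(1-s)&&(\mathrm{Re}\,s\ll0)\,.
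\end{align*}
\end{proposition}

The references assume $\CA(n,0)$ throughout, but it plays no role in this proposition. Indeed, the proposition follows from the gauge estimates for Whittaker functions on $P_n(\BA)$ and from the formulas
\[ f_\eta(h)=\sum_\gamma W_\eta(\gamma h)\,,\qquad
f'_\eta(h)=\int_{M_{l\times m}(\BA)}\sum_\gamma\widetilde W_\eta(\gamma\,\overline u(x)\,{}^th^{-1}w_{n,m})\,dx\,,\]
where $\gamma\in U_m(F)\bs G_m(F)$. The first is \cite[Lemma 2.1]{JLi16}. The second is obtained from the first, applied to $\widetilde\pi$, by Fourier expansions along unipotent subgroups of $Q$.

By the local theory (\cite[Theorem 2.7]{JPSS83}, \cite[Theorem 2.1]{Ja09}), the quotient $E_v(s)=\Psi_v(s)/L(s,\pi_v\times\tau_v)$ is entire, and
\begin{equation}\label{LocalFE}
\widetilde\Psi_v(1-s)=\omega_{\tau_v}(-1)^{n-1}\epsilon(s,\pi_v\times\tau_v,\psi_v)L(1-s,\widetilde\pi_v\times\widetilde\tau_v)E_v(s)\,,
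\end{equation}
where $\omega_{\tau_v}$ is the central character. For finite $v$, $E_v$ is a polynomial in $q_v^{\pm s}$, equal to $1$ for almost all $v$. For infinite $v$, $\Psi_v$ is bounded at infinity in vertical strips, so that $E_v$ grows at most exponentially there.

Now let $n,m\geq1$ be arbitrary. For a finite place $v$, the supercuspidal supports of the irreducible representations of $G_m(F_v)$ form a disjoint union of irreducible affine varieties, the \emph{inertial classes}. Infinitely many of them consist of supercuspidal representations of $G_m(F_v)$; we call these classes supercuspidal. An inertial class of $G_m(F_S)$ is a product $\Omega=\prod_{v\in S}\Omega_v$ of local ones. It is a point if $S$ is empty. A regular function on $\Omega$, extended by $0$ to the other classes, defines an element of the Bernstein center \cite{BD84}. This element acts on every smooth representation of $G_m(F_S)$, commutes with all intertwining maps, and acts on an irreducible representation by the value of the function at its support.

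Let $\pi_v$ be irreducible generic. For a point $(\rho_i)$ of $\Omega_v$ put
\[ y_v=\prod_iL(1,\widetilde\pi_v\times\widetilde\rho_i)^{-1}\,,\qquad
y'_v=\prod_i\epsilon(0,\pi_v\times\rho_i,\psi_v)L(0,\pi_v\times\rho_i)^{-1}\,.\]
These are non-zero regular functions on $\Omega_v$. By the multiplicativity of $\gamma$-factors (\cite[Theorem 3.1]{JPSS83}), every generic $\tau_v$ with support in $\Omega_v$ satisfies
\begin{equation}\label{Gamma}
y_v(\tau_v[s])\,\gamma(s,\pi_v\times\tau_v,\psi_v)=y'_v(\tau_v[s])\,.
\end{equation}
If $\pi_v$ is supercuspidal and $m<n$, all the $L$-factors are $1$. In that case $y_v=1$ and $y'_v$ is invertible.

Let $\CT(\Omega)$ be the set of cuspidal automorphic representations $\tau$ of $G_m(\BA)$ whose component at $S$ has its support in $\Omega$. For a function $z$ on $\Omega$, we write $z(\tau)$ for its value at this support.

We say that a generic representation $\pi^S$ of $G_n(\BA^S)$ satisfies \emph{condition $\CA(n,m;\Omega)$} if there are regular functions $z\neq0$ and $z'$ on $\Omega$ with the following property. For all $\tau\in\CT(\Omega)$, with at most finitely many exceptions up to twisting by $|\det|^s$, the two sides of
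\begin{equation}\label{FE}
z(\tau[s])\,L^S(s,\pi\times\tau)=z'(\tau[s])\,\epsilon^S(s,\pi\times\tau,\psi)\,L^S(1-s,\widetilde\pi\times\widetilde\tau)
\end{equation}
extend to the same entire function, and this function is bounded in vertical strips. For $S$ empty, this condition follows from $\CA(n,m)$. It becomes weaker as $S$ grows.

\begin{lemma}\label{Enlarge}
Suppose that $\pi^S$ satisfies $\CA(n,m;\Omega)$. Let $w\notin S$ be a finite place and $\Omega_w$ an inertial class of $G_m(F_w)$. Then $\pi^{S\cup\{w\}}$ satisfies $\CA(n,m;\Omega\times\Omega_w)$, with no new exceptions.
\end{lemma}

\textsc{Proof:} Multiply \eqref{FE} by $y_w(\tau_w[s])L(s,\pi_w\times\tau_w)^{-1}$, which is a polynomial in $q_w^{\pm s}$. By \eqref{Gamma} we obtain the identity for $S\cup\{w\}$, with the functions $zy_w$ and $z'y'_w$. \qed

\medskip
The main result of this paper is the following.

\begin{theorem}\label{Main}
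Let $n\geq2$ and $m\geq[\frac n2]$. Let $S$ be a finite set of finite places, $\Omega$ an inertial class of $G_m(F_S)$ and $\pi^S$ a generic representation of $G_n(\BA^S)$. If $n=2m+1$, assume that the central character of $\pi^S$ is the restriction of an idele class character. If $\pi^S$ satisfies $\CA(n,m;\Omega)$, then $\pi^S$ is automorphic.
\end{theorem}

The proof of Lemma \ref{Enlarge} applies to each $\tau$ separately, so the theorem contains the following statement.

\begin{corollary}\label{Single}
Let $\pi$ be a generic representation of $G_n(\BA)$, $n\geq2$, and let $m\geq[\frac n2]$. If $n=2m+1$, assume $\CA(n,0)$. If $L(s,\pi\times\tau)$ is nice for all $\tau\in\CT(\Omega)$, then $\pi^S$ is automorphic. In particular, $\CA(n,m)$ implies that $\pi$ is automorphic.
\end{corollary}

One rank cannot detect cuspidality in general, since a representation induced from $n$ unitary idele class characters satisfies $\CA(n,m)$ for all $m\geq2$. Adding the lower ranks gives the conjecture.

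\begin{corollary}\label{Cuspidal}
If a generic representation $\pi$ of $G_n(\BA)$, $n\geq 2$, satisfies $\CA(n,j)$ for $0\leq j\leq[\frac n2]$, then $\pi$ is cuspidal automorphic. Hence $U_\xi=V_\xi$ for every vector $\xi$.
\end{corollary}

Finally, a known construction shows that the bound on $m$ is optimal over a number field. Let $n\geq5$ and let $v\notin S$ be a finite place of residual characteristic greater than $n$. By \cite{Ad23}, $G_n(F_v)$ has two inequivalent supercuspidal representations $\rho_1,\rho_2$ with the same central character and the same $\gamma$-factors for all twists of rank less than $[\frac n2]$. Take a cuspidal representation $\Pi$ with $\Pi_v\simeq\rho_1$ and replace this component by $\rho_2$. The resulting $\pi$ satisfies $\CA(n,j)$ for all $j<[\frac n2]$, but $\pi^S$ is not automorphic, by (L) and (JS). For $n=4$ an example of this kind is due to Piatetski-Shapiro \cite{PS76}.

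\section{Linear forms outside $S$}

In this section $S$ is not empty, and $\pi$ is a generic representation of $G_n(\BA)$ on a space $\CV=\CV_S\otimes\CV^S$. A \emph{form} is a linear form on $\CV$ or $\CV^S$ which is continuous in the archimedean component. The group $G_n(F)$ acts on forms on the right, through $\pi$ or $\pi^S$. If $\lambda$ is a form on $\CV$ and $\xi\in\CV_S$, we denote by $\lambda\ev\xi$ the form $\eta\mapsto\lambda(\xi\otimes\eta)$ on $\CV^S$.

For $r\geq1$, let $K_r\subset G_n(F_S)$ be the product of the principal congruence subgroups of level $\mathfrak p_v^r$, and let $\fa_r$ be the set of elements of $F$ which lie in $\mathfrak p_v^r$ for every $v\in S$. For a subgroup $R$ of $G_n$ put
\[ R(r)=R(F)\cap K_r\,.\]
No condition is imposed outside $S$. Every matrix in $I_n+M_n(\fa_r)$ is invertible and belongs to $G_n(r)$. If $\lambda$ is invariant under $R(F)$ and $K_r$ fixes $\xi$, then $\lambda\ev\xi$ is invariant under $R(r)$.

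All our unipotent groups are products of root subgroups. Let $N$ be such a group, $\chi$ a character of $N(\BA)$ trivial on $N(F)$, and $\lambda$ an $N(F)$-invariant form on $\CV$. We put
\[ \lambda^{N,\chi}(\eta)=\int_{[N]}\lambda(\pi(u)\eta)\overline\chi(u)\,du\,,\]
and we omit $\chi$ when it is understood. Subgroups of $N$ carry the restriction of $\chi$. Suppose that $\gamma\in G_n(F)$ normalizes $N$ and fixes $\lambda$, and put $\chi^\gamma(u)=\chi(\gamma u\gamma^{-1})$. A change of variables gives
\begin{equation}\label{Conj}
\lambda^{N,\chi^\gamma}\ev\xi=\lambda^{N,\chi}\ev{\pi_S(\gamma)\xi}\cdot\gamma\,.
\end{equation}

\begin{lemma}\label{Up}
Let $N_0$ be a normal subgroup of $N$, and let $\lambda,\lambda'$ be $N(F)$-invariant forms. If $\lambda^{N_0}\ev\xi=\lambda'^{\,N_0}\ev{\xi'}$, then $\lambda^N\ev\xi=\lambda'^{\,N}\ev{\xi'}$. In particular, $\lambda^N\ev\xi\neq0$ implies $\lambda^{N_0}\ev\xi\neq0$.
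\end{lemma}

\textsc{Proof:} The form $\lambda^{N_0}$ is $N(F)$-invariant and $(\lambda^{N_0})^N=\lambda^N$. The same holds for $\lambda'$, so we may assume that $N_0$ is trivial. Choose $r$ such that $K_r$ fixes $\xi$ and $\xi'$. By weak approximation, every $u\in N(\BA)$ has the form $\gamma kg$ with $\gamma\in N(F)$, $k\in N(F_S)\cap K_r$ and $g\in N(\BA^S)$. Then, for $\eta\in\CV^S$,
\[ \lambda(\pi(u)(\xi\otimes\eta))=\lambda\ev\xi(\pi^S(g)\eta)=\lambda'(\pi(u)(\xi'\otimes\eta))\,,\]
and we integrate over $u$. The last assertion is the case $\lambda'=0$. \qed

\medskip
The next lemma goes in the opposite direction, at the cost of changing the vector at $S$. Suppose that $N=N_0\rtimes X$ with $X\simeq\mathbb G_a^d$. For $y\in F^d$ define a character of $N(\BA)$ by $\chi_y(u_0x)=\chi(u_0x)\psi(y\cdot x)$. Fourier expansion on $[X]$ gives
\begin{equation}\label{Fourier}
\lambda^{N_0}=\sum_{y\in F^d}\lambda^{N,\chi_y}\,,
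\end{equation}
with absolute convergence on each vector. We say that a subgroup $R$ of $G_n$ is \emph{transitive for} $(N_0,N)$ if it normalizes $N$ and, for every $r\geq1$,
\[ \{\chi^\gamma:\gamma\in R(r)\}=\{\chi_y: y\in(\fa_r)^d\}\,.\]
We denote by $R(r)_\chi$ the stabilizer of $\chi$ in $R(r)$.

\begin{lemma}\label{Down}
Let $R$ be transitive for $(N_0,N)$, let $\lambda$ be invariant under $N(F)$ and $R(F)$, and let $\xi$ be fixed by $K_r$. There is a vector $\xi_r\in\CV_S$ such that
\[ \lambda^{N_0}\ev{\xi_r}=\sum_{\gamma\in R(r)_\chi\bs R(r)}\lambda^N\ev\xi\cdot\gamma\,.\]
The sum converges absolutely on each vector. It is a non-zero form if $\lambda^N\ev\xi\neq0$.
\end{lemma}

\textsc{Proof:} Let $C=\prod_{v\in S}(\mathfrak p_v^r)^d$. Choose $\phi\in C_c^\infty(X(F_S))$ such that $\int\phi(x)\psi(y\cdot x)\,dx=1_C(y)$ for $y\in F_S^d$, and put
\[ \xi_r=\int_{X(F_S)}\phi(x)\overline\chi(x)\pi_S(x)\xi\,dx\,.\]
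The form $\lambda^{N,\chi_y}$ transforms by $\chi_y$ under $N(\BA)$. Therefore
\[ \lambda^{N,\chi_y}\ev{\xi_r}=1_C(y)\,\lambda^{N,\chi_y}\ev\xi\,.\]
We insert this in \eqref{Fourier}. The characters which remain are the $\chi^\gamma$ with $\gamma\in R(r)$. These $\gamma$ fix $\xi$, so \eqref{Conj} gives the formula. Taking $y=0$, we also find $\lambda^N\ev{\xi_r}=\lambda^N\ev\xi$. The last assertion then follows from Lemma \ref{Up}. \qed

\medskip
We say that two $N(F)$-invariant forms $\lambda,\lambda'$ \emph{meet on} $N$ if there are $\xi,\xi'\in\CV_S$ such that
\[ \lambda^N\ev\xi=\lambda'^{\,N}\ev{\xi'}\neq0\,.\]
Suppose that this is so, that $R$ is transitive for $(N_0,N)$, and that $R(F)$ fixes both forms. Applying Lemma \ref{Down} to both with the same $r$, we see that they meet on $N_0$.

\begin{lemma}\label{Exchange}
Let $N=N_0\rtimes X$ and $N'=N_0\rtimes X'$, where $X=\{x(s)\}$ and $X'=\{x'(t)\}$ are root subgroups. Let $N$ and $N'$ carry characters $\chi$ and $\chi'$ which agree on $N_0(\BA)$. Suppose that $x'(t)x(s)x'(t)^{-1}x(s)^{-1}$ lies in $N_0$, and that $\chi$ takes the value $\psi(st)$ on it. If two forms invariant under $N(F)$ and $N'(F)$ meet on $N$, then they meet on $N'$.
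\end{lemma}

\textsc{Proof:} By hypothesis $X'$ normalizes $N$ and $X$ normalizes $N'$. For $s,t\in F$ we have
\[ \chi^{x'(t)}=\chi_t\,,\qquad (\chi')^{x(s)}=\chi'_{-s}\,.\]
Thus $X'$ is transitive for $(N_0,N)$, and the two forms meet on $N_0$, say $\lambda^{N_0}\ev\xi=\lambda'^{\,N_0}\ev{\xi'}\neq0$. By \eqref{Fourier} for $N'$, there is a $y\in F$ with $\lambda^{N',\chi'_y}\ev\xi\neq0$. By Lemma \ref{Up}, this form equals $\lambda'^{\,N',\chi'_y}\ev{\xi'}$. Applying \eqref{Conj} with $\gamma=x(-y)$, we obtain
\[ \lambda^{N',\chi'}\ev{\pi_S(\gamma)\xi}=\lambda'^{\,N',\chi'}\ev{\pi_S(\gamma)\xi'}\neq0\,,\]
as required. \qed

\section{Proof of Theorem \ref{Main}}

We first prove the theorem under three additional assumptions, which will be removed at the end:
\begin{itemize}
\item[(a)] $n=2m$ or $n=2m+1$;
\item[(b)] $\Omega_w$ is supercuspidal for some $w\in S$;
\item[(c)] condition $\CA(n,m;\Omega)$ holds without exceptions.
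\end{itemize}
For each $v\in S$ choose an auxiliary supercuspidal representation $\pi_v$ of $G_n(F_v)$, and put $\pi=\pi_S\otimes\pi^S$. Supercuspidal representations exist with any central character, so if $n=2m+1$ we can and do arrange that $\pi$ satisfies $\CA(n,0)$. The forms $\bU$ and $\bV$ are those of $\pi$. For $\xi\in\CV_S$ we write $W_\xi$ for its Whittaker function on $G_n(F_S)$. The group $Y$ carries the character $\psi_{U_n}$.

\begin{proposition}\label{Analytic}
There are $\xi,\xi'\in\CV_S$ such that $\bU^Y\ev\xi=\bV^Y\ev{\xi'}$ and $W_\xi(I_n)\neq0$.
\end{proposition}

\textsc{Proof:} Let $z,z'$ be as in \eqref{FE}, and let $y'=\prod_{v\in S}y'_v$ be the invertible function on $\Omega$ given by \eqref{Gamma}. We extend $z$, $z'$ and $z'/y'$ by $0$ outside $\Omega$. Let $Z$ and $Z'$ be the elements of the Bernstein center of $G_m(F_S)$ which, for every irreducible $\rho$, act on the contragredient of $\rho[-\frac{n-m}2]$ by $z(\rho)$ and $(z'/y')(\rho)$ respectively. They act on $\CV_S$, which is a smooth representation of $G_m(F_S)$.

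The restriction of Whittaker functions to $G_m(F_S)$ is an intertwining map on $\CV_S$. Its image contains the representation compactly induced from $\psi_{U_m}$ (\cite{GK75}), and every irreducible generic representation is a quotient of the latter. Every supercuspidal support is that of a generic representation, and $z\neq0$. Hence $Z$ does not annihilate the image. After a translation by an element of $G_m(F_S)$, we find a pure tensor $\xi_0\in\CV_S$ with $W_{Z\xi_0}(I_n)\neq0$. We put
\[ \xi=Z\xi_0\,,\qquad \xi'=Z'\xi_0\,.\]
By linearity and continuity, it suffices to prove that $f_{\xi\otimes\eta}=f'_{\xi'\otimes\eta}$ for every pure tensor $\eta\in\CV^S$.

Both functions are cuspidal on $G_m$. Indeed, as a function of the vector at $S$, a constant term factors through a Jacquet module for a proper parabolic subgroup of $G_m(F_w)$. By (b), these Jacquet modules of $Z\CV_S$ and $Z'\CV_S$ are $0$.

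Let $\varphi$ be a decomposable form in a unitary cuspidal representation $\tau$. Let $E(s)=\prod_vE_v(s)$ be formed with $\xi_0\otimes\eta$ and $\varphi$. The integrals $I$ and $I'$ are $G_m(F_S)$-invariant pairings of $\pi$ with $\tau[s-\frac{n-m}2]$. So applying $Z$ or $Z'$ to the vector multiplies them by $z(\tau[s])$ or $(z'/y')(\tau[s])$. The $L$-factors at $S$ are $1$, and the signs in \eqref{LocalFE} have product $1$. Proposition \ref{Integrals} therefore gives
\begin{align*}
I(s,\xi\otimes\eta,\varphi)&=z(\tau[s])\,L^S(s,\pi\times\tau)\,E(s)\,,\\
I'(s,\xi'\otimes\eta,\varphi)&=z'(\tau[s])\,\epsilon^S(s,\pi\times\tau,\psi)\,L^S(1-s,\widetilde\pi\times\widetilde\tau)\,E(s)\,.
\end{align*}
If $\tau\notin\CT(\Omega)$, both sides vanish in each line. If $\tau\in\CT(\Omega)$, then by \eqref{FE} the two integrals extend to the same entire function, of at most exponential growth in vertical strips. This function is bounded on vertical lines far to the right and far to the left, where one of the integrals converges absolutely. By the Phragm\'en--Lindel\"of principle it is bounded in vertical strips.

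Let $\alpha$ be a smooth function of compact support on the group $|\BA^\times|$, and put
\[ \Phi(h)=\bigl(f_{\xi\otimes\eta}(h)-f'_{\xi'\otimes\eta}(h)\bigr)\,\alpha(|\det h|)\,.\]
This function is continuous, cuspidal and integrable on $[G_m]$. Writing $\alpha$ as an inverse Mellin transform and shifting the contour, we find that $\int\Phi\varphi=0$. By continuity this holds for every smooth form $\varphi$ in every unitary cuspidal representation.

For $\beta\in C_c^\infty(G_m(\BA))$, the convolution $\Phi*\beta$ has the same orthogonality property. It is cuspidal and of uniform moderate growth, and $|\det|$ stays in a compact set on its support. So it is rapidly decreasing (\cite[I.2]{MW95}), hence square integrable. By the spectral decomposition of the space of cusp forms it is $0$. Since $\alpha$ and $\beta$ are arbitrary, $f_{\xi\otimes\eta}=f'_{\xi'\otimes\eta}$. \qed

\medskip
From now on the $L$-functions are no longer needed. Put $i_0=2m+1-n$, which is $0$ or $1$, and rename the basis as follows:
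\[ (e_1,\dots,e_n)=(b_1,\dots,b_m,\,a_{i_0},\dots,a_m)\,.\]
We index matrix entries by basis vectors, so that $u_{p,q}$ is the coefficient of $p$ in $u(q)$. Thus $P$ is the stabilizer of the coordinate form $a_m^*$, and $Q$ is the stabilizer of $a_{i_0}$. The unipotent groups introduced below carry the character
\begin{equation}\label{Chi}
\chi(u)=\psi\Bigl(\sum_{i=i_0}^{m-1}u_{a_i,a_{i+1}}+\sum_{j=1}^{m-1}u_{b_j,b_{j+1}}\Bigr)\,.
\end{equation}

For $1\leq k\leq m$, let $B_k$ be the plane with basis $(b_k,a_k)$. Let $D_0=Fa_0$ if $n$ is odd and $D_0=0$ if $n$ is even, and put $D_k=D_0\oplus B_1\oplus\dots\oplus B_k$. For $0\leq k\leq m$, let $H_k$ be the unipotent radical of the stabilizer of the flag
\[ D_k\subset D_{k+1}\subset\dots\subset D_m\,.\]
Then $H_m$ is trivial, and
\[ H_{k-1}=H_k\rtimes X_k\,,\qquad X_k=\mathrm{Hom}(B_k,D_{k-1})\,.\]
For $k\geq1$, the restriction of $\chi$ to $H_k$ is $\psi$ of the sum of the traces of the blocks $\mathrm{Hom}(B_{j+1},B_j)$, $j\geq k$. It is therefore fixed by any element which preserves $D_0$ and acts on all the planes $B_j$ by the same matrix.

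\begin{proposition}\label{Meet}
The forms $\bU$ and $\bV$ meet on $H_1$.
\end{proposition}

\textsc{Proof:} Call a function $c:\{1,\dots,m\}\to\{i_0,\dots,m\}$ \emph{admissible} if $c(j+1)-c(j)\in\{0,1\}$ for all $j<m$. It defines a relation on the basis:
\begin{align*}
a_i\prec a_{i'}&\iff i<i'\,,& a_i\prec b_j&\iff i<c(j)\,,\\
b_j\prec b_{j'}&\iff j<j'\,,& b_j\prec a_i&\iff c(j)<i\,.
\end{align*}
This is a strict partial order, because $c$ is non-decreasing. Let $N_c$ be the group of matrices with unit diagonal whose off-diagonal entries $u_{p,q}$ vanish unless $p\prec q$. Since $a_m$ is maximal and $a_{i_0}$ is minimal, $N_c\subset P\cap Q$. No basis vector lies strictly between $a_i$ and $a_{i+1}$, nor between $b_j$ and $b_{j+1}$. Hence \eqref{Chi} is a character of $N_c(\BA)$.

For the constant function $c=i_0$ we have $N_c=U_mY$, and $\chi$ is the restriction of $\psi_{U_n}$. Proposition \ref{Analytic} and Lemma \ref{Up} give $\bU^{N_c}\ev\xi=\bV^{N_c}\ev{\xi'}$. To see that this form is not $0$, adjoin to $N_c$ the root subgroups in the positions $(b_1,a_{i_0}),\dots,(b_m,a_{i_0})$, in this order. Each group so obtained is normal in the next, and the last one is $U_n$. Now
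\[ \bU^{U_n,\psi_{U_n}}\ev\xi(\eta)=W_{\xi\otimes\eta}(I_n)\]
is not identically $0$, since $W_\xi(I_n)\neq0$. By Lemma \ref{Up}, $\bU^{N_c}\ev\xi\neq0$. So the forms meet on $N_c$.

Next let $c$ and $c'$ be admissible functions which differ only at $j$, with $c(j)=k$ and $c'(j)=k+1$. The order of $c'$ is obtained from that of $c$ by deleting the relation $b_j\prec a_{k+1}$ and adding the relation $a_k\prec b_j$. As both orders are transitive, neither of these two relations factors through a third vector. Consequently $N_c\cap N_{c'}$ is normal in both groups. Its complements are the root subgroup $X$ in position $(b_j,a_{k+1})$ and the root subgroup $X'$ in position $(a_k,b_j)$. The commutator of $x'(t)$ and $x(s)$ is the elementary matrix with entry $st$ in position $(a_k,a_{k+1})$. By Lemma \ref{Exchange}, if the forms meet on $N_c$, they meet on $N_{c'}$.

Put $c_k(j)=\min(j,k)$ for $i_0\leq k\leq m$. We pass from $c_k$ to $c_{k+1}$ by raising the values at $j=m,m-1,\dots,k+1$ in turn, and all the intermediate functions are admissible. Since $c_{i_0}$ is constant and $N_{c_m}=H_0$, the forms meet on $H_0$.

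If $n$ is even, then $H_0=H_1$ and the proof is finished. If $n$ is odd, let $R$ be the group of the maps
\[ \gamma(t,u):\quad a_0\mapsto ta_0\,,\quad b_j\mapsto b_j\,,\quad a_j\mapsto a_j+ub_j\qquad(1\leq j\leq m)\,.\]
It is contained in $P$, and also in the product of $Q$ and the center. By $\CA(n,0)$, the group $R(F)$ fixes both $\bU$ and $\bV$. This is the only use we make of the central character. The group $R$ normalizes $H_0$ and fixes $\chi$ on $H_1$. If we view $x\in X_1$ as a linear form on $B_1$, then
\[ \chi^{\gamma(t,u)}(x)=\psi\bigl(t\,x(a_1)-tu\,x(b_1)\bigr)\,.\]
When $t$ runs over $1+\fa_r$ and $u$ over $\fa_r$, the pair $(t-1,-tu)$ runs over $\fa_r\times\fa_r$. So $R$ is transitive for $(H_1,H_0)$, and the forms meet on $H_1$. \qed

\medskip
Let $\Delta$ be the group of the maps $\delta(t)$ which fix every $a_i$ and send $b_j$ to $b_j+ta_j$ for all $j$. It is contained in $Q$ but not in $P$.

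\begin{proposition}\label{Descent}
Let $1\leq k\leq m$. There are $\xi\in\CV_S$ and $r\geq1$ such that $\bU^{H_k}\ev\xi$ is non-zero and invariant under $\Delta(r)$.
\end{proposition}

\textsc{Proof:} For $k\geq1$, the group $\Delta$ normalizes $H_k$ and fixes $\chi$ on it. In particular $\bV^{H_1}$ is invariant under $\Delta(F)$. The case $k=1$ thus follows from Proposition \ref{Meet}.

Let $k\geq2$, and suppose that $\nu=\bU^{H_{k-1}}\ev\xi$ is non-zero and invariant under $\Delta(r)$. We increase $r$ so that $K_r$ fixes $\xi$. Let $R=GL(D_{k-1})$, acting trivially on $B_k,\dots,B_m$. It is contained in $P$, normalizes $H_{k-1}$ and fixes $\chi$ on $H_k$. For $\gamma\in R(F)$ and $x\in X_k(\BA)$ we have
\[ \chi^\gamma(x)=\psi\bigl(b_{k-1}^*(\gamma x(b_k))+a_{k-1}^*(\gamma x(a_k))\bigr)\,.\]
When $\gamma$ runs over $R(r)$, the two rows $b_{k-1}^*\gamma-b_{k-1}^*$ and $a_{k-1}^*\gamma-a_{k-1}^*$ run independently over all the linear forms on $D_{k-1}$ with coefficients in $\fa_r$. So $R$ is transitive for $(H_k,H_{k-1})$. Lemma \ref{Down} gives a non-zero form
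\[ \mu=\bU^{H_k}\ev{\xi_r}=\sum_{\gamma\in R(r)_\chi\bs R(r)}\nu\cdot\gamma\,.\]
An element $\delta\in\Delta(r)$ normalizes $R$ and lies in $K_r$, so it normalizes $R(r)$. Since it fixes $\chi$ on $H_{k-1}$, it also normalizes $R(r)_\chi$. Using $\nu\cdot\delta=\nu$, we find
\[ \mu\cdot\delta=\sum_\gamma\nu\cdot(\delta^{-1}\gamma\delta)=\mu\,.\]
This completes the induction. \qed

\begin{lemma}\label{Generation}
The group generated by $P(r)$ and $\Delta(r)$ contains $G_n(2r)$.
\end{lemma}

\textsc{Proof:} Choose $t\in F$ of valuation exactly $r$ at each $v\in S$, and put $\delta=\delta(t)$. Then $a_m^*\delta=a_m^*+tb_m^*$. Let $g\in G_n(2r)$. The row $y=t^{-1}(a_m^*g-a_m^*)\delta$ has its entries in $\fa_r$. Let $p\in P(r)$ be obtained from $I_n$ by adding $y$ to the row indexed by $b_m$. Then
\[ a_m^*\delta p=a_m^*\delta+ty=a_m^*g\delta\,.\]
So $g$ and $\delta p\delta^{-1}$ have the same last row, and $g\in P(r)\,\delta p\delta^{-1}$. \qed

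\medskip
\textsc{Proof of Theorem \ref{Main}:} Assume first (a), (b) and (c). Since $H_m$ is trivial, Proposition \ref{Descent} gives a non-zero form $\mu=\bU\ev\xi$ which is invariant under $\Delta(r)$ for $r$ large. It is also invariant under $P(r)$ for $r$ large. By Lemma \ref{Generation}, we can choose $r$ so that $\mu$ is invariant under $G_n(r)$.

By weak approximation, $G_n(\BA)=G_n(F)K_rG_n(\BA^S)$. For $\eta\in\CV^S$, the formula
\[ \phi_\eta(\gamma kg)=\mu(\pi^S(g)\eta)\,,\qquad \gamma\in G_n(F),\ k\in K_r,\ g\in G_n(\BA^S)\,,\]
therefore defines a smooth function on $[G_n]$. The map $\eta\mapsto\phi_\eta$ is non-zero and commutes with $G_n(\BA^S)$. Over a number field, $\phi_\eta$ has moderate growth, because $\mu$ is continuous on a Casselman--Wallach representation. It has an infinitesimal character, so it is an automorphic form when $\eta$ is finite under a maximal compact subgroup. Over a function field, $\phi_\eta$ generates an admissible representation at each place outside $S$, and is again an automorphic form (\cite[Sections 4 and 5]{BJ79}). Take a non-zero automorphic form $\phi_\eta$. The representation of $G_n(\BA)$ which it generates has an irreducible quotient $\Pi$, and its restriction to $G_n(\BA^S)$ is a sum of copies of $\pi^S$. Hence $\Pi_v\simeq\pi_v$ for all $v\notin S$.

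Now assume only (a). Let $w\notin S$ be any finite place. We can choose a supercuspidal class $\Omega_w$ which contains the component of no exceptional $\tau$. By Lemma \ref{Enlarge} and the case just treated, $\pi^{S\cup\{w\}}$ is automorphic. By (JS), its cuspidal support $\Sigma$ does not depend on $w$. Using two different places $w$, we see that $\pi_v$ is a subquotient of $I_v(\Sigma)$ for every $v\notin S$. By (L), $\pi^S$ is automorphic.

It remains to treat the case $n<2m$. Then $m\geq2$. Put $k=2m-n$. For $t\in\mathbb R^k$, let $\Theta(t)$ be the multiset of the idele class characters $|\cdot|^{it_1},\dots,|\cdot|^{it_k}$. For an irreducible representation $\rho$ of $G_n(F_v)$, let $\rho\times\Theta_v(t)$ be the representation of $G_{2m}(F_v)$ induced from $\rho$ and the components of these characters. By generic irreducibility of parabolic induction, it is irreducible if the $t_j$ avoid a countable set depending on $\rho$. Its Langlands data are then those of $\rho$ together with the $k$ characters.

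Call $t$ \emph{general} if $\pi_v\times\Theta_v(t)$ is irreducible for all $v\notin S$. These are then the components of a generic representation of $G_{2m}(\BA^S)$, whose twisted $L$- and $\epsilon$-factors are the products of those of $\pi^S$ and of the $k$ characters. Since $m\geq2$, each character satisfies $\CA(1,m)$ by \cite{GJ72}, hence $\CA(1,m;\Omega)$ by Lemma \ref{Enlarge}. As $\Omega$ is irreducible, a product of non-zero regular functions on it is non-zero. Multiplying the identities \eqref{FE}, we see that the new representation satisfies $\CA(2m,m;\Omega)$. By case (a) it is automorphic. Let $\Sigma(t)$ be its cuspidal support.

For general $t$ and $t'$, (JS) gives
\[ \Sigma(t)+\Theta(t')=\Sigma(t')+\Theta(t)\,.\]
Taking $\Theta(t')$ disjoint from $\Theta(t)$, we find that $\Sigma(t)=\Sigma+\Theta(t)$ for some $\Sigma$. The same identity shows that $\Sigma$ does not depend on $t$. The $I_v(\Sigma)$ have countably many irreducible subquotients $\rho$ in all, so we can choose a general $t$ for which all the $\rho\times\Theta_v(t)$ are irreducible. They are then the irreducible subquotients of $I_v(\Sigma(t))$. Thus, for every $v\notin S$, we have $\pi_v\times\Theta_v(t)\simeq\rho\times\Theta_v(t)$ for some subquotient $\rho$ of $I_v(\Sigma)$. Comparing Langlands data gives $\pi_v\simeq\rho$. By (L), $\pi^S$ is automorphic. \qed

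\medskip
\textsc{Proof of Corollary \ref{Cuspidal}:} By Corollary \ref{Single}, $\pi$ is automorphic. Write its cuspidal support as $\sigma_1[t_1],\dots,\sigma_d[t_d]$, with $\sigma_i$ unitary and real $t_1\leq\dots\leq t_d$. Let $T$ be a large finite set of places containing the infinite ones. Recall that $L^T(s,\sigma_i\times\widetilde\sigma_j)$ has no zero with $\mathrm{Re}\,s\geq1$, and has a pole at $s=1$ when $i=j$ (\cite{JS81}, \cite{Sh81}; see \cite[Appendice B]{Laf02} for function fields). It follows that
\[ L^T(s,\pi\times\widetilde\sigma_1)=\prod_iL^T(s+t_i,\sigma_i\times\widetilde\sigma_1)\]
has a pole at $s=1-t_1$. In the same way, $L^T(s,\widetilde\pi\times\sigma_d)$ has a pole at $s=1+t_d$. Local $L$-factors have no zeros, so neither $L(s,\pi\times\widetilde\sigma_1)$ nor $L(s,\pi\times\widetilde\sigma_d)$ is nice. If $d\geq2$, one of $\sigma_1$ and $\sigma_d$ has rank at most $[\frac n2]$, contrary to the hypothesis. Hence $d=1$ and $\pi$ is cuspidal. Then $U_\xi$ and $V_\xi$ are two Fourier expansions of the same cusp form. \qed

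\end{document}
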